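\documentclass[12pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Int}{int}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem*{outline}{Outline}

\begin{document}

\title{Existence of Bartnik mass minimizers in axisymmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bartnik conjectured that the infimum defining his quasi-local mass is attained by a static vacuum extension. We carry out the direct method for this problem in the class of axisymmetric extensions, with no perturbative assumption. If the Bartnik mass of a region is less than the mass of a Schwarzschild black hole with the same boundary area, then every mass-minimizing sequence subconverges to a weak extension, and no mass is lost in the limit. Outside the minimizing hull of the region, the limit is a smooth, asymptotically flat solution of the static vacuum Einstein equations with positive potential.
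\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a compact Riemannian 3-ball of nonnegative scalar curvature whose boundary $\Sigma$ has positive mean curvature. Its Bartnik mass \cite{Ba1} is the infimum of the ADM masses of asymptotically flat manifolds of nonnegative scalar curvature that contain $\Omega$ without hiding it behind a small neck. Bartnik conjectured \cite{Ba1,Ba2} that the infimum is attained, by a metric that may be singular along $\Sigma$ and is \emph{static vacuum} outside $\Omega$. The latter means that
\begin{equation}\label{static}
N\Ric_g=\nabla^2_gN,\qquad \Delta_gN=0
\end{equation}
for a positive function $N$ tending to $1$ at infinity.

Corvino \cite{Cor} and Anderson--Jauregui \cite{AJ} proved that a sufficiently regular minimizer is static. Much less is known about existence. There is no regular minimizer for certain flat balls whose boundary touches itself \cite{AJ}, or for non-round horizons \cite{MS}, so a general theorem has to allow some degeneration. Static extensions have been constructed near Euclidean and Schwarzschild data \cite{Miao,AH1,AAEH}, and An and Huang \cite{AH2} showed that those near Euclidean space minimize mass locally. Sequences with mass tending to zero were treated by Dong and Song \cite{DS}. In axisymmetry, the static extension problem was studied numerically by Cederbaum, Rinne, and Strehlau \cite{CRS}.

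Jauregui and Lee \cite{JL} describe a direct approach: extract a possibly non-smooth limit of a minimizing sequence, and show that it is a minimizer. Their lower semicontinuity theorem for the mass addresses one step of this program. One must also produce the limit, show that it still contains $\Omega$, and prove that it is smooth and static. We take these steps for axisymmetric metrics. We use Bray's non-degeneracy condition \cite{Bray} that $\Omega$ be outward-minimizing, and write $m_B(\Omega)$ for the infimum over axisymmetric extensions. (See \cite{Jau} for the other variants.)

\begin{thm}\label{main}
Let $\Omega$ be an axisymmetric Riemannian 3-ball of nonnegative scalar curvature whose boundary $\Sigma$ has positive mean curvature. Assume
\begin{equation}\label{subcritical}
m_B(\Omega)<\sqrt{|\Sigma|/16\pi}.
\end{equation}
Then every mass-minimizing sequence of admissible extensions has a subsequence converging to a weak Brill metric $g$ on $\R^3$ with the following properties.
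\begin{enumerate}[(a)]
\item The interior of $\Omega$ embeds isometrically in $(\R^3,g)$, and the least area of a surface of revolution enclosing it is $|\Sigma|$.
\item The minimizing hull $K$ of $\Omega$ is compact. On $\R^3\setminus K$ the metric $g$ is smooth, asymptotically flat, and static vacuum.
\item The ADM mass of $g$ equals $m_B(\Omega)$.
\end{enumerate}
\end{thm}

Definitions are in sections \ref{bg1} and \ref{bg2}. In brief, a weak Brill metric is an axisymmetric metric whose scalar curvature is a nonnegative measure, and $K$ is the region swept out by the enclosing surfaces of area exactly $|\Sigma|$. Thus the static equations hold from infinity up to the place where the constraint is saturated. If $\Omega$ is its own hull, they hold on the whole exterior.

Neither $\Omega$ nor the sequence is assumed close to any model. For example, \eqref{subcritical} holds for every outward-minimizing region with boundary area greater than $16\pi m^2$ in an axisymmetric manifold of nonnegative scalar curvature and mass $m$. To our knowledge, Theorem \ref{main} is the first non-perturbative existence result for Bartnik minimizers beyond the explicit ones in Euclidean and Schwarzschild space. It is not the full conjecture: the competitors are axisymmetric, and we prove neither uniqueness nor smoothness up to $\partial K$.

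\medskip

The proof starts from Brill's formula \cite{Brill}, which writes the mass as a Dirichlet energy plus a matter term. This formula has been used to prove mass inequalities \cite{Dain,Chr} and stability of the positive mass theorem \cite{Bry}. Here it provides a weak limit. The region $\Omega$ sits in each extension through a univalent function, and the first danger is that these functions converge to a constant. In that case we can make the Willmore energy of a surface near $\Sigma$ arbitrarily small at negligible cost in mass, and the Hawking mass bound of Huisken and Ilmanen \cite{HI} contradicts \eqref{subcritical}.

To obtain the static equations we vary the members of the sequence, about which we have only energy bounds. Each variation must leave $\Omega$ unchanged and outward-minimizing, with no error. We achieve the first by solving a Dirichlet problem in the orbit half-plane. The second is the delicate point, because a surface can send a thin finger far along the axis at almost no cost in area. We show that such a finger can always be cut off with a strict gain. A first family of variations then shows that the limit has no matter or defect measure outside $K$, even at infinity. A second family, which includes Schiffer variations of the conformal structure, yields the static potential as a Lagrange multiplier, as Bartnik's heuristic predicts (cf.\ \cite{AJ}).

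\begin{outline}
Sections \ref{bg1} and \ref{bg2} contain background and the definition of weak Brill metrics. Fingers are treated in section \ref{tubes}. Section \ref{limit} constructs the limit and its hull, and section \ref{variations} proves the basic variational inequality. Theorem \ref{main} is proved in section \ref{mainproof}, which ends with comments on the hypotheses. A smoothing lemma is proved in the appendix.
\end{outline}

\section{Background I: Brill metrics; the Bartnik mass; prior results}\label{bg1}

\subsection{Brill metrics}
Let $(\rho,z,\phi)$ be cylindrical coordinates on $\R^3$, and let $r=|x|$. \emph{Axisymmetric} means invariant under the group $O(2)$ generated by reflections in planes containing the $z$-axis. All functions, measures, and sets in $\R^3$ will be axisymmetric. We view them also as objects on the closure of
$$\Pi=\{\zeta=z+i\rho:\rho>0\},$$
or, after reflection, on $\C$. The operators $\nabla,\Div,\Delta$ and the measure $dx=2\pi\rho\,d\rho\,dz$ are those of Euclidean $\R^3$, and $\Delta_2=\partial_\rho^2+\partial_z^2$.

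\begin{definition}
A \emph{smooth Brill metric} is a smooth metric on $\R^3$ with integrable scalar curvature, of the form
\begin{equation}\label{brill}
g=e^{-2U}\left(e^{2\alpha}(d\rho^2+dz^2)+\rho^2d\phi^2\right).
\end{equation}
Here $U$ and $\alpha$ are smooth, $\alpha=0$ on the axis, and for each $k\geq0$ the $k$th derivatives of $U$, $\alpha$, and $g_{ij}-\delta_{ij}$ are $O(r^{-1-k})$.
\end{definition}

The form \eqref{brill} is only a choice of coordinates for an axisymmetric asymptotically flat metric \cite{Chr}. Put
\begin{equation}\label{mu}
\mu=\tfrac12e^{2\alpha-2U}R_g=-\Delta_2\alpha+2\Delta U-|\nabla U|^2 .
\end{equation}
Brill's formula \cite{Brill,Chr} for the ADM mass is
\begin{equation}\label{mass}
m(g)=\frac1{8\pi}\int_{\R^3}\left(\mu+|\nabla U|^2\right)dx .
\end{equation}
If $U$ tends to a constant $c$ at infinity, a dilation restores the normalization, and the right side of \eqref{mass} acquires a factor $e^{-c}$. This will only happen with $c\to0$, and we make such dilations without comment.

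Set $f=\log\rho-U$ and $\omega=\log\rho+\alpha-2U$, so that $g=e^{2\omega-2f}|d\zeta|^2+e^{2f}d\phi^2$. On $\Pi$, equation \eqref{mu} becomes
\begin{equation}\label{omega}
-\Delta_2\omega=\mu+|\nabla f|^2 .
\end{equation}
In particular, $\omega$ is superharmonic when $R_g\geq0$. The surface of revolution $S$ generated by a curve $c$ has
\begin{equation}\label{area}
\area(c)=2\pi\int_ce^\omega|d\zeta|,\qquad
\int_SH^2dA=\int_Se^{-\alpha}(H_0+\partial_n\alpha-2\partial_nU)^2dA_0,
\end{equation}
where $H_0$, $n$, and $dA_0$ are Euclidean.

Our variations will leave the smooth class slightly. A \emph{piecewise smooth Brill metric} is obtained from a smooth one by adding to $\alpha$ a Lipschitz function $\beta$ with the following properties: $\beta=0$ on the axis, $|\nabla\beta|=O(r^{-2})$, and $-\Delta_2\beta$ is the sum of a bounded function of order $r^{-4}$ and a bounded nonnegative density on a smooth compact curve. Then $\mu$ is a finite measure, and we define $m(g)$ by \eqref{mass}.

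\begin{lemma}\label{smoothing}
A piecewise smooth Brill metric $g$ with $\mu\geq0$ is a uniform limit of smooth Brill metrics $g^\eps$ of nonnegative scalar curvature with $m(g^\eps)\to m(g)$. Either of the following can be arranged in addition.
\begin{enumerate}[(a)]
\item If $S$ is a smooth sphere of revolution near which $\beta$ is smooth on $\overline\Pi$, then $\int_SH^2dA$ converges to its value for $g$.
\item If $\beta$ vanishes near a smoothly embedded closed ball $E$, then $g^\eps=g$ on $E$.
\end{enumerate}
\end{lemma}

\subsection{The Bartnik mass}
From now on $\Omega$ is as in Theorem \ref{main}. Recall that a bounded set is \emph{outward-minimizing} if no bounded set containing it has smaller perimeter.

\begin{definition}
An \emph{extension} of $\Omega$ is a smooth Brill metric $g$ with $R_g\geq0$, together with an equivariant isometric embedding $\Phi:\Omega\to(\R^3,g)$. It is \emph{admissible} if $\Phi(\Omega)$ is outward-minimizing. The infimum of $m(g)$ over admissible extensions is $m_B=m_B(\Omega)$.
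\end{definition}

Identify a meridian disk of $\Omega$ conformally with $\{|\zeta|\leq1\}$, so that the axis is the real diameter. After a Euclidean isometry, $\Phi$ becomes a univalent holomorphic function that is real on the real axis, with $\Phi(0)=0$ and $\Phi'(0)>0$. We always normalize in this way. The region $\Omega_0=\{|\zeta|\leq\frac12\}$ is the \emph{core} of $\Omega$.

An \emph{inner region} is a set $\Omega'=\{\operatorname{dist}(\cdot,\Sigma)\geq\delta\}\subset\Omega$, with $\delta>0$ so small that the parallel surfaces between $\partial\Omega'$ and $\Sigma$ are smooth and mean convex. Inner regions are outward-minimizing in every admissible extension. Indeed, intersecting a set $E\supset\Omega'$ with $\Omega$ does not increase its perimeter, and $|\partial(E\cap\Omega)|\geq|\partial\Omega'|$ by the divergence theorem.

\subsection{Prior results}
We use the following consequence of the weak inverse mean curvature flow.

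\begin{thm}[Huisken--Ilmanen \cite{HI}]\label{HIthm}
Let $g$ be a smooth asymptotically flat metric on $\R^3$ with $R_g\geq0$, and let $E$ be a smoothly embedded closed ball. Among the bounded sets of least perimeter containing $E$ there is a largest, the \emph{hull} $E'$. Its boundary is a connected $C^{1,1}$ surface, and
$$m(g)\geq\sqrt{\frac{|\partial E'|}{16\pi}}\left(1-\frac1{16\pi}\int_{\partial E}H^2dA\right).$$
\end{thm}

This combines the Hawking mass bound for $\partial E'$ with the inequality $\int_{\partial E'}H^2\leq\int_{\partial E}H^2$. The boundary is connected because, by minimality, both $E'$ and its complement are.

\section{Background II: superharmonic conformal factors and weak Brill metrics}\label{bg2}

\subsection{Superharmonic conformal factors}
Superharmonic functions are always taken lower semicontinuous. Suppose superharmonic functions $\omega_j$ converge to $\omega$ as distributions on $\Pi$. Then they converge in $L^1_{\rm loc}$, and the mean value inequality gives
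\begin{equation}\label{liminf}
\liminf_{j\to\infty}\omega_j(x_j)\geq\omega(x)\quad\text{whenever }x_j\to x .
\end{equation}
For each $x$ there is a sequence $x_j\to x$ with $\omega_j(x_j)\to\omega(x)$.

Reshetnyak's theorem \cite[\S7]{Res} states that on a compact domain with piecewise smooth boundary, containing no atom of $-\Delta_2\omega$ of mass at least $2\pi$, the intrinsic distances defined by $e^{\omega_j}|d\zeta|$ converge uniformly to the one defined by $e^{\omega}|d\zeta|$. Near such an atom $p$ we have $e^\omega\geq c/|\zeta-p|$, so paths of finite length avoid these atoms. Hence:

\begin{thm}[Reshetnyak]\label{Resthm}
Let $c$ be a compact path in $\Pi$ of finite length $\ell>0$ for $e^\omega|d\zeta|$, and let $x_j,y_j$ converge to its endpoints. Then $x_j$ and $y_j$ are joined, within any given neighborhood of $c$, by paths of length at most $\ell+o(1)$ for $e^{\omega_j}|d\zeta|$.
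\end{thm}

We also use the Cheng--Yau estimate \cite{CY}: if $h>0$ is harmonic on a compact geodesic ball of radius $d$ in a surface of nonnegative curvature, then $|\nabla h|\leq Ch/d$ at the center, with $C$ universal.

\begin{lemma}\label{closing}
For a smooth Brill metric with $R_g\geq0$, each $y\in\Pi$ is joined to the axis by a path $c$ with $\area(c)\leq C\rho(y)e^{\omega(y)}$, where $C$ is universal.
\end{lemma}

\begin{proof}
The function $\rho$ is harmonic on the nonnegatively curved surface $(\Pi,e^{2\omega}|d\zeta|^2)$, and its gradient has length $e^{-\omega}$. So the ball of radius $2C\rho(y)e^{\omega(y)}$ about $y$ is not precompact. Since $e^\omega/\rho$ is bounded between positive constants, this ball contains points with $\rho$ arbitrarily small. Such points are arbitrarily close to the axis.
\end{proof}

\subsection{Weak Brill metrics}
The Dirichlet Green's function of $\Pi$ is
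$$G(x,y)=\frac1{4\pi}\log\left(1+\frac{4\rho(x)\rho(y)}{|x-y|^2}\right).$$
For a finite measure $\lambda$ on $\R^3$, put
$$P[\lambda](x)=\frac1{2\pi}\int\frac{G(x,y)}{\rho(y)}\,d\lambda(y),$$
where the kernel is extended continuously to $y$ on the axis. If $\lambda=F\,dx$, this is the Green potential of $F$. Let $\dot H^1\subset L^6$ be the completion of $C_c^\infty(\R^3)$ in the norm $\|\nabla U\|_{L^2}$.

For $U\in C_c^\infty$, let $B=B[U]=-2P[\Delta U\,dx]$, so that $\Delta_2B=2\Delta U$ and $B=0$ on the axis. Multiply by $\rho B$ and integrate over $\Pi$. Since $\int BB_\rho\,d\rho=0$, we get $\int|\nabla B|^2dx=2\int\nabla U\cdot\nabla B\,dx$. Therefore $B$ extends to a linear operator on $\dot H^1$ of norm at most $2$. By \eqref{mu}, a smooth Brill metric satisfies $\alpha=B[U]+P[(\mu+|\nabla U|^2)dx]$.

\begin{definition}
A \emph{weak Brill metric} is a metric \eqref{brill} with $U\in\dot H^1$ and
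$$\alpha=B[U]+P[\lambda],\qquad\lambda=\nu+|\nabla U|^2dx,$$
where $\nu\geq0$ is a finite measure on $\R^3$. Its \emph{mass} is $\lambda(\R^3)/8\pi$. We say $g_j$ \emph{converges} to $g$ if $U_j\rightharpoonup U$ in $\dot H^1$ and $\omega_j\to\omega$ in $L^1_{\rm loc}(\Pi)$.
\end{definition}

Equation \eqref{omega} holds with $\nu$ in place of $\mu\,dx$. So $\omega$ is superharmonic, and $\area(c)$ is defined by \eqref{area}.

\begin{lemma}\label{compact}
Fix $m_0>0$.
\begin{enumerate}[(a)]
\item Every sequence of weak Brill metrics of mass at most $m_0$ has a convergent subsequence, along which $\lambda_j\rightharpoonup\lambda$ locally.
\item These metrics satisfy $e^\omega\geq w(\rho):=c\rho\exp(-C\rho^{-1/2})$, where $c,C>0$ depend only on $m_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take weak limits $U$ and $\lambda$. Then $\lambda\geq|\nabla U|^2dx$ and $B[U_j]\rightharpoonup B[U]$. The Green potential of a test function on $\Pi$, divided by $\rho$, is continuous on $\R^3$ and vanishes at infinity. So $P[\lambda_j]\to P[\lambda]$ as distributions, which proves (a).

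For (b), write
\begin{equation}\label{split}
\omega=\log\rho+A+P[\lambda],\qquad A=B[U]-2U,\qquad \|\nabla A\|_{L^2}^2\leq Cm_0 .
\end{equation}
Average over the disk of radius $\rho/2$ about the given point. We have $P[\lambda]\geq0$, and the average of $|A|$ is at most $C\rho^{-1/2}\|A\|_{L^6}$.
\end{proof}

\section{Thin tubes about the axis}\label{tubes}

The next lemma says that a thin finger along the axis has a cross-section much smaller than the lateral area beyond it.

\begin{lemma}\label{cut}
Given $m_0,\Lambda>0$ and $a<b$, there is $\rho_0>0$ with the following property. For every weak Brill metric of mass at most $m_0$ and every Borel function $\varrho:(a,b)\to(0,\rho_0]$, there is $z\in(a,b)$ such that
$$\Lambda\int_0^{\varrho(z)}e^{\omega(\rho,z)}d\rho<\int_z^be^{\omega(\varrho(t),t)}dt .$$
\end{lemma}

\begin{proof}
Constants depend only on $m_0,\Lambda,a,b$. We first find $I\subset(a,b)$ with $|I|\geq(b-a)/2$ such that
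\begin{equation}\label{goodlines}
c\rho^{5/4}\leq e^{\omega(\rho,z)}\leq C\rho^{3/4}\qquad\text{for }z\in I,\ 0<\rho\leq1 .
\end{equation}
On almost every line $z=\text{const}$, the precise representative of $A$ is locally absolutely continuous and \eqref{split} holds at every point. For three quarters of the $z\in(a,b)$ we have $\int_0^1(A_\rho^2+A^2)\rho\,d\rho\leq C$. On these lines the Cauchy--Schwarz inequality gives $|A|\leq C+C\sqrt{\log(1/\rho)}$.

To estimate $P[\lambda]$, let $x=(\rho,z)$ and $y=(\rho',z')$. Considering separately the case $\rho/2\leq\rho'\leq2\rho$, we find
$$\frac{G(x,y)}{\rho'}\leq\frac{C\rho}{\rho^2+(z-z')^2}+\frac1{\rho'}\log\left(1+\frac{8\rho'^2}{(z-z')^2}\right),$$
where the last term is omitted if $\rho'=0$. The first term contributes at most a multiple of the Hardy--Littlewood maximal function of the projection of $\lambda$ to the axis. The second is independent of $\rho$, and its integral in $z$ is a universal constant. Hence $\sup_\rho P[\lambda](\rho,z)\leq C$ for three quarters of the $z\in(a,b)$. This proves \eqref{goodlines}.

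Let $\ell(z)=\int_{I\cap(z,b)}\varrho^{5/4}dt$, which is positive for almost every $z\in I$. If the conclusion fails, then $\ell\leq C\varrho^{7/4}$ on $I$. Thus $-\ell'\geq c\ell^{5/7}$ almost everywhere on $I$, and so $\ell(a)^{2/7}\geq c|I|$. Since $\ell(a)\leq\rho_0^{5/4}(b-a)$, this is impossible for small $\rho_0$.
\end{proof}

\begin{definition}
Let $O$ be a bounded connected open set containing the origin. An \emph{enclosing arc} for $O$ is a bounded, locally Lipschitz path $c:\R\to\Pi\setminus O$ along which $\rho\to0$ at both ends, with $z>0$ near the initial end and $z<0$ near the final end. It is \emph{minimizing} if its area is finite and least among enclosing arcs.
\end{definition}

These arcs generate the enclosing surfaces in Theorem \ref{main}. For a smooth Brill metric, an enclosing arc can be truncated and joined to the axis at arbitrarily small cost, and it then bounds a set containing $O$. In an extension, the hull of $\Phi(\Omega)$ is axisymmetric by uniqueness. Its boundary is therefore generated by a minimizing arc for $\Phi(\Int\Omega)$.

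\begin{lemma}\label{fingers}
Fix $m_0>0$ and $0<a<b$. Let $Q=\{\rho\leq\rho_0,\ z\geq a\}$, and call $Q\cap\{\rho=\rho_0\}$ its side. For all small $\rho_0$, the following hold for metrics of mass at most $m_0$.
\begin{enumerate}[(a)]
\item Let $(g,\Phi)$ be an extension. If $\Phi(\Omega_0)$ misses $Q$ and $\Phi(\Omega)$ misses the side of $Q$, then $\Phi(\Omega)\cap Q\subset\{z<b\}$.
\item Let $c$ be a minimizing arc for $O$ in a weak Brill metric. If $O$ misses $Q$ and $c$ misses the side of $Q$, then $c\cap Q\subset\{z<b\}$.
\end{enumerate}
The same is true after reflecting in $z=0$, or multiplying $a,b,\rho_0$ by any $R\geq1$.
\end{lemma}

\begin{proof}
By the trace and Poincar\'e inequalities in $\Omega$, there is $\Lambda\geq1$ such that $|E\cap\Sigma|\leq\Lambda|\partial E\cap\Int\Omega|$ for sets $E\subset\Omega\setminus\Omega_0$. Use this $\Lambda$ in Lemma \ref{cut}.

Suppose (a) fails. By connectedness, $\Phi(\Int\Omega)$ meets $Q$ at each height $z\in(a,b)$. Let $\varrho(z)$ be the largest radius in $\Phi(\Omega)\cap Q$ at that height, and let $z$ be given by Lemma \ref{cut}. The part $E$ of $\Phi(\Omega)\cap Q$ above height $z$ violates the choice of $\Lambda$.

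Suppose (b) fails. After reaching height $b$ in $Q$, the arc $c$ must leave $Q$ through the bottom. Let $\varrho(z)$ be its radius when it first descends to height $z$. For the $z$ given by Lemma \ref{cut}, replace everything before that moment by the horizontal segment from the axis. This strictly decreases the area, a contradiction.

The last assertion holds because scaling down by $R$ divides the mass by $R$ and preserves ratios of areas.
\end{proof}

\begin{cor}\label{confine}
Given $m_0$, there are $R_1,R_2$ such that $\Phi(\Omega)\subset\{r<R_1\}$ for every extension of mass at most $m_0$. Moreover, in a weak Brill metric of mass at most $m_0$, a minimizing arc of area at most $|\Sigma|$ for a set $O\subset\{r<R_1\}$ lies in $\{r<R_2\}$.
\end{cor}

\begin{proof}
By Lemma \ref{compact}(b), there is $R_0$ such that $\rho\leq R_0$ on every enclosing arc of area at most $|\Sigma|$, and hence on $\Phi(\Omega)$. Koebe's theorems give $\Phi'(0)\leq4R_0$ and $\Phi(\Omega_0)\subset\{r\leq8R_0\}$. Now apply Lemma \ref{fingers}(a) with $(a,b)=(R,2R)$ and Lemma \ref{fingers}(b) with $(a,b)=(2R,4R)$, for large $R$.
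\end{proof}

\section{Convergence of minimizing sequences}\label{limit}

\paragraph{\emph{Setup:}}
Let $(g_j,\Phi_j)$ be admissible extensions with $m(g_j)\to m_B$. We pass to subsequences freely. By Lemma \ref{compact}, $g_j$ converges to a weak Brill metric $g$. By Corollary \ref{confine}, $\Phi_j$ converges locally uniformly in the open disk to a function $\Phi$, which is either univalent or constant.

\subsection{The region does not collapse}

\begin{prop}\label{nocollapse}
$\Phi$ is univalent.
\end{prop}

\begin{proof}
Suppose instead that $\delta_j=\Phi_j'(0)\to0$. By Koebe's theorems, we may assume $\Phi_j/\delta_j$ converges locally uniformly to a univalent function $\Psi$. Fix an inner region $\Omega'$, a number $R>\max_{\Omega'}|\Psi|$, and $\Lambda>0$. Add to $\alpha_j$ the superharmonic function
$$\beta_j=\Lambda\min\left(\frac\rho{\delta_j},\ \frac{R^2\delta_j\rho}{r^2}\right).$$
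We obtain a piecewise smooth Brill metric with $\mu\geq0$ and mass $m(g_j)+O(\Lambda R^2\delta_j)$. Since $\beta_j\geq0$, every surface enclosing $\Omega'$ still has area at least the original $|\partial\Omega'|$.

On $\Omega'$, the functions $\beta_j\circ\Phi_j$ converge smoothly to $\Lambda v$, where $v=\im\Psi$. By \eqref{area}, the new integral of $H^2$ over $\partial\Omega'$ converges to
$$\mathcal W(\Lambda)=\int_{\partial\Omega'}e^{-\Lambda v}(H+\Lambda\partial_nv)^2dA,$$
where now $H$, $n$, and $dA$ refer to the metric of $\Omega$. On the meridian disk, $v$ and $\partial_nv$ are odd under reflection, and $v$ is comparable to the distance from the axis. So $|\partial_nv|\leq Cv$, and $\mathcal W(\Lambda)\to0$ as $\Lambda\to\infty$ by dominated convergence.

Apply Lemma \ref{smoothing}(a) and Theorem \ref{HIthm}, and let $j\to\infty$. For large $\Lambda$ this gives
$$m_B\geq\sqrt{\frac{|\partial\Omega'|}{16\pi}}\left(1-\frac{\mathcal W(\Lambda)}{16\pi}\right).$$
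Letting $\Lambda\to\infty$ and then $\Omega'\to\Omega$ contradicts \eqref{subcritical}.
\end{proof}

Put $O=\Phi(\Int\Omega)$. On compact subsets of $O$, the metrics $g_j$ are push-forwards of a fixed metric under smoothly converging maps. So $\Phi$ is an isometry from $\Int\Omega$ to $(O,g)$.

\subsection{The limit is outward-minimizing}

\begin{prop}\label{outmin}
Every enclosing arc $c$ for $O$ has $\area_g(c)\geq|\Sigma|$.
\end{prop}

\begin{proof}
Assume $\area_g(c)<\infty$, and fix an inner region $\Omega'$ and $\eps>0$. Each end of $c$ has $\int|d\zeta|/\rho=\infty$. So there are points $y^\pm$ on the two ends, with $\pm z>0$, at which $\rho<\eps$ and $\rho e^\omega<\eps$. Choose $y_j^\pm\to y^\pm$ with $\omega_j(y_j^\pm)\to\omega(y^\pm)$. By Theorem \ref{Resthm}, for large $j$ the points $y_j^\pm$ are joined outside $\Phi_j(\Omega')$ by a path of $g_j$-area at most $\area_g(c)+\eps$.

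By Lemma \ref{closing}, each $y_j^\pm$ is joined to the axis by a path of area at most $C\eps$. By Lemma \ref{compact}(b), these two paths lie in $\{\rho<\rho_\eps\}$, where $\rho_\eps\to0$ as $\eps\to0$, independently of $j$. Stop each when it first meets the axis or $\Phi_j(\Omega')$. Since $\Phi_j(\Omega')$ contains a fixed ball about the origin, neither path has crossed $z=0$ by then. A path that stops on $\Phi_j(\partial\Omega')$ does so near the corresponding pole. We continue it to that pole along $\Phi_j(\partial\Omega')$, at a cost that tends to zero with $\eps$, uniformly in $j$.

The result is an enclosing arc for $\Phi_j(\Int\Omega')$, so its area is at least $|\partial\Omega'|$. Let $\eps\to0$ and then $\Omega'\to\Omega$.
\end{proof}

\subsection{Convergence of hulls}

\begin{definition}
Take the closure of the union of $O$ and all surfaces generated by enclosing arcs of $g$-area $|\Sigma|$. Let $W$ be the unbounded component of its complement. The \emph{minimizing hull} of $\Omega$ in $(\R^3,g)$ is $K=\R^3\setminus W$.
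\end{definition}

The set $K$ is compact by Proposition \ref{outmin} and Corollary \ref{confine}. It is connected, since the closure of each of these surfaces separates $O$ from infinity. So there is a conformal map $F$ from $W\subset\C$ onto the exterior of a disk of radius $t_0>0$ about $0$, which is real on the real axis and satisfies $F=\zeta+O(1)$. For $t>t_0$ put
$$D_t=\{\zeta\in W:|F(\zeta)|>t\}.$$

\begin{prop}\label{hulls}
Let $(\tilde g_i,\tilde\Phi_i)$ be extensions of bounded mass, not assumed admissible. Suppose $\tilde\omega_i\to\omega$ as distributions and $\tilde\Phi_i\to\Phi$ locally uniformly. Then for each $t>t_0$, the hull of $\tilde\Phi_i(\Omega)$ in $(\R^3,\tilde g_i)$ misses $\overline{D_t}$ for all large $i$.
\end{prop}

\begin{proof}
The boundary of the hull is generated by a minimizing arc $c_i$ of area at most $|\Sigma|$. By Corollary \ref{confine}, these arcs lie in a fixed half-annulus $\{\rho\geq0,\ \delta\leq r\leq R_2\}$. Give it the length pseudometric $w(\rho)|d\zeta|$ of Lemma \ref{compact}(b). The quotient is a compact metric space in which the two segments of the axis become distinct points $p^\pm$.

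The $c_i$ have bounded length in this space. So any subsequence has a further subsequence converging uniformly, after reparametrization, to a path from $p^+$ to $p^-$. This path avoids $O$, and by \eqref{liminf} it has $g$-area at most $|\Sigma|$. It contains an enclosing arc $c$, and $\area_g(c)\geq|\Sigma|$ by Proposition \ref{outmin}. Thus $\area_g(c)=|\Sigma|$, so $c\subset K$, and the rest of the path is constant. It follows that $c_i$ eventually misses any compact subset of $W\cap\Pi$.

It remains to exclude fingers. Choose $0<a<b<b'$ so that the ray $z\geq a$ of the axis lies in $W$ and the segment $[a,b']$ misses $\overline{D_t}$. Take $\rho_0$ so small that Lemma \ref{fingers} applies to both $(a,b)$ and $(b,b')$, that $Q=\{\rho\leq\rho_0,\ z\geq a\}$ lies in $W$, and that
$$\overline{D_t}\cap\{\rho\leq\rho_0,\ z>0\}\subset\{z>b'\}.$$
For large $i$, the side of $Q$ misses $c_i$, and hence misses $\tilde\Phi_i(\Omega)$. Also $\tilde\Phi_i(\Omega_0)\subset O$ misses $Q$. Lemma \ref{fingers}(a) gives $\tilde\Phi_i(\Omega)\cap Q\subset\{z<b\}$, and then Lemma \ref{fingers}(b) gives $c_i\cap Q\subset\{z<b'\}$. The same argument applies for $z<0$. So $c_i$ misses the connected unbounded set $\overline{D_t}$, and so does the hull.
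\end{proof}

Applied to $(g_j,\Phi_j)$ itself, this proof shows that an enclosing arc of area $|\Sigma|$ exists, and that $\Phi_j(\Omega)$ eventually misses each $\overline{D_t}$.

\section{Variations away from the hull}\label{variations}

Fix $t'>t>t_0$, and write $D=D_t$, $D'=D_{t'}$, and $\Gamma=\{\xi\in\overline\Pi:|\xi|=t\}$. Define
$$\kappa_\infty=\frac{\im F}\rho\left(1-\frac{t^2}{|F|^2}\right),\qquad
\kappa_\xi=\frac{\im F}\rho\cdot\frac{|F|^2-t^2}{|F-\xi|^2|F-\bar\xi|^2}\quad(\xi\in\Gamma).$$
These are smooth positive functions on $D\subset\R^3$, and $\rho\kappa_\infty$ and $\rho\kappa_\xi$ are $\Delta_2$-harmonic. For non-real $\xi$, the function $\rho\kappa_\xi$ is a positive multiple of the Poisson kernel of $D\cap\Pi$ with pole $F^{-1}(\xi)$. We have $\kappa_\infty\to1$ at infinity, and on $D'$ the functions $\kappa_\xi$ are uniformly comparable to $r^{-2}$.

The next proposition bounds the cost of correcting a scalar curvature error in $D'$ without changing the metric outside $D$.

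\begin{prop}\label{firstvar}
There is a constant $C_0$ with the following property. Let $s_i\downarrow0$, let $\tilde g_i$ be piecewise smooth Brill metrics with equivariant isometric embeddings $\tilde\Phi_i:\Omega\to\R^3\setminus\overline D$, and let $\sigma_i$ be bounded functions with compact support in $D'$. Assume:
\begin{enumerate}[(i)]
\item $\tilde\mu_i+s_i\sigma_i\geq0$ and $m(\tilde g_i)=m_B+o(s_i)$;
\item outside $D'$, the pair $(\tilde g_i,\tilde\Phi_i)$ is the pullback of $(g_{j_i},\Phi_{j_i})$, with $j_i\to\infty$, by diffeomorphisms converging to the identity;
\item $\|\nabla\tilde U_i\|_{L^2}^2\leq8\pi m_B+1$, and $\tilde\omega_i\to\omega$ as distributions;
\item $\sigma(\varphi)=\lim\int\varphi\sigma_i\,dx$ exists for each smooth $\varphi$ on $D$ having a limit at infinity, and the convergence is uniform for $\varphi\in\{\kappa_\xi\}$.
\end{enumerate}
Then
\begin{equation}\label{varineq}
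\sigma(\kappa_\infty)+C_0\max_{\xi\in\Gamma}\sigma(\kappa_\xi)^+\geq0 .
\end{equation}
\end{prop}

\begin{proof}
Let $S$ be a bounded function supported in $D'$, with $S=O(r^{-4})$. Let $\beta$ be its Green potential in $D\cap\Pi$, extended by zero. Then $-\Delta_2\beta$ equals $S$ plus the density $-\partial_n\beta$ on $\partial D$, where $n$ points into $D$. This density is nonnegative provided
\begin{equation}\label{sign}
\int\kappa_\xi S\,dx\leq0\qquad\text{for all }\xi\in\Gamma .
\end{equation}
The function $\rho-\rho\kappa_\infty$ is the bounded harmonic function on $D\cap\Pi$ with boundary values $\rho$. So Green's formula gives
\begin{equation}\label{total}
\int_{\R^3}(-\Delta_2\beta)\,dx=\int\kappa_\infty S\,dx .
\end{equation}

To arrange \eqref{sign}, we add a little mass far away. Fix a nonzero smooth radial function $v_1$ that vanishes for $r\leq1$, is subharmonic, and is harmonic for $r\geq2$. Put $v(x)=v_1(x/R)$ and, for $c\geq0$,
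$$\tau=-2c\Delta v+2c\nabla\tilde U_i\cdot\nabla v+c^2|\nabla v|^2 .$$
For large $R$ the function $v$ is supported in $D'$, and by (iii)
$$\int\kappa_\xi\tau\,dx\leq c\left(-C^{-1}R^{-1}+CR^{-3/2}+CcR^{-1}\right).$$
Fix $R$ so large that the right side is at most $-c/C_1$ for all small $c$, with $C_1$ independent of $i$ and $\xi$. Now choose
$$c=C_1s_i\max_\xi\left(\int\kappa_\xi\sigma_i\,dx\right)^+,\qquad S=s_i\sigma_i+\tau .$$
Then $c=O(s_i)$ and \eqref{sign} holds.

Consider the piecewise smooth Brill metric defined by $\tilde U_i+cv$ and $\tilde\alpha_i+\beta$. By \eqref{mu}, its $\mu$ is $\tilde\mu_i+s_i\sigma_i$ plus a nonnegative density on $\partial D$, so it is nonnegative. By \eqref{mass} and \eqref{total}, its mass $m$ satisfies
\begin{equation}\label{newmass}
8\pi m\leq8\pi m_B+s_i\int\kappa_\infty\sigma_i\,dx+Cc+o(s_i).
\end{equation}
By (iii) and (iv), its $\omega$ converges to that of $g$ as distributions.

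Fix $t''\in(t_0,t)$. By (ii) and Proposition \ref{hulls}, $\tilde\Phi_i(\Omega)$ misses $\overline{D_{t''}}$ for large $i$. Using Lemma \ref{smoothing}(b), we make the metric smooth without changing it outside $D_{t''}$, keeping \eqref{newmass} and the convergence of $\omega$. We now have extensions of $\Omega$ to which Proposition \ref{hulls} applies. For large $i$, the hull of $\Omega$ therefore lies in the unchanged region. By (ii), this region is isometric to part of an admissible extension, so the hull has perimeter at least $|\Sigma|$.

Thus the new extensions are admissible, and $m\geq m_B$. Divide \eqref{newmass} by $s_i$ and let $i\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{mainproof}

Part (a) and the compactness of $K$ were proved in section \ref{limit}. We keep the notation of section \ref{variations}.

\subsection*{Step 1: no matter or defect outside $K$}
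Pass to a subsequence so that
$$\mu_j\,dx\rightharpoonup\nu_1,\qquad|\nabla(U_j-U)|^2dx\rightharpoonup\nu_2$$
as measures on the compact space $\R^3\cup\{\infty\}$. Then $\nu=\nu_1+\nu_2$ on $\R^3$, and $8\pi m_B=\lambda(\R^3)+(\nu_1+\nu_2)(\{\infty\})$. We claim that $\nu_1$ and $\nu_2$ vanish on $W\cup\{\infty\}$.

Let $\chi,\chi'$ be smooth functions with values in $[0,1]$, supported in $D'$, such that $\chi=1$ near infinity and $\chi'=1$ near the support of $\chi$. Choose $\hat U_j\in C_c^\infty$ converging to $U$ in $\dot H^1$. Cut off $\chi$ on an annulus $\{R_j\leq r\leq2R_j\}$ to get $\chi_j$, and put
$$V_j=-\chi_j(U_j-\hat U_j).$$
If $R_j$ grows fast enough, then $(\chi-\chi_j)\mu_j\to0$ in $L^1$ and $V_j+\chi(U_j-U)\to0$ in $\dot H^1$. In particular $V_j\rightharpoonup0$ and $\nabla U_j\cdot\nabla V_j\,dx\rightharpoonup-\chi\nu_2$.

Near the support of $\nabla\chi'$, the functions $B[V_j]$ are $\Delta_2$-harmonic, vanish on the axis, and tend weakly to zero. So they tend to zero in $C^1$ there. Hence
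$$E_j=\Delta_2(\chi'B[V_j])-2\Delta V_j$$
is supported in a fixed compact set and tends to zero uniformly.

For $0<s<1$, consider the metric defined by $U_j+sV_j$ and $\alpha_j+s\chi'B[V_j]$. It has
$$\tilde\mu=\mu_j-sE_j-2s\nabla U_j\cdot\nabla V_j-s^2|\nabla V_j|^2,$$
and its mass is $m(g_j)-\frac s{8\pi}\int E_j\,dx$. Thus $\tilde\mu+s\sigma_{j,s}=(1-s\chi_j)\mu_j\geq0$, where
$$\sigma_{j,s}=-\chi_j\mu_j+E_j+2\nabla U_j\cdot\nabla V_j+s|\nabla V_j|^2 .$$
Take $s_i\to0$ and $j_i\to\infty$ with $m(g_{j_i})=m_B+o(s_i)$. Proposition \ref{firstvar} applies with $\sigma=-\chi(\nu_1+2\nu_2)\leq0$, and gives $\int\kappa_\infty\chi\,d(\nu_1+2\nu_2)\leq0$. Since $t,t',\chi$ are arbitrary, the claim follows. Consequently
\begin{equation}\label{noloss}
\nu(W)=0,\qquad\lambda(\R^3)=8\pi m_B,
\end{equation}
and on each $D_t$ we have $\mu_j\to0$ in $L^1$ and $\nabla U_j\to\nabla U$ in $L^2$.

\subsection*{Step 2: the multiplier}
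Let $V\in C_c^\infty(D')$, and let $b$ be a smooth complex function with compact support in $D'\cap\Pi$. Extend $b$ by $b(\bar\zeta)=\overline{b(\zeta)}$, and let $Y$ be the bounded solution of $Y_{\bar\zeta}=b$ with $Y(0)=0$. For small $s$, the map $\psi_s=\zeta+sY$ is a diffeomorphism of $\C$ that preserves $\Pi$ and is holomorphic off the support of $b$. Define $g_{j,s}$ by
$$f_{j,s}=f_j\circ\psi_s-sV,\qquad\omega_{j,s}=\omega_j\circ\psi_s+\log|\partial_\zeta\psi_s|-2sV .$$
Off the support of $b$ this is $e^{-2sV}\psi_s^*g_j$. So it is a smooth Brill metric with the same mass as $g_j$, and it contains $\Omega$ through $\psi_s^{-1}\circ\Phi_j$. The function
$$\sigma_{j,s}=s^{-1}\left(|\partial_\zeta\psi_s|^2\,\mu_j\circ\psi_s-\mu_{j,s}\right)$$
vanishes off the supports of $V$ and $b$, and $\mu_{j,s}+s\sigma_{j,s}\geq0$.

Let $\mu_s$ be the distribution obtained by the same construction from $g$. By Step 1, $\sigma_{j,s}\to-\mu_s/s$ on $D'$ as $j\to\infty$, and $\mu_0=0$ there. Changing variables by $\psi_s$ shows that $\mu_s$ is differentiable at $s=0$ as a distribution. So as $s\to0$, we have
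$$-\mu_s/s\to\sigma^{V,b}=-2\Delta V+2\nabla U\cdot\nabla V+\sigma^b,$$
where $\sigma^b$ is real-linear in $b$. Both limits hold in the dual of $C^k$ for a fixed $k$. Along a diagonal sequence, Proposition \ref{firstvar} shows that \eqref{varineq} holds for every $\sigma^{V,b}$.

The pairs $(V,b)$ form a real vector space. By \eqref{varineq}, the assignment
$$\left(\xi\mapsto\sigma^{V,b}(\kappa_\xi)\right)\longmapsto-\sigma^{V,b}(\kappa_\infty)$$
is a well-defined linear functional on a subspace of $C(\Gamma)$, dominated by $\varphi\mapsto C_0\max\varphi^+$. By the Hahn--Banach theorem, it is given by a measure $\theta\geq0$ on $\Gamma$. Put
$$\kappa=\kappa_\infty+\int_\Gamma\kappa_\xi\,d\theta(\xi),\qquad h=\rho\kappa,\qquad N=\kappa e^U .$$
Then $\kappa$ is smooth and positive on $D$, $\kappa\to1$ at infinity, $\Delta_2h=0$, and
\begin{equation}\label{EL}
\sigma^{V,b}(\kappa)=0\qquad\text{for all }V,b .
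\end{equation}

\subsection*{Step 3: the static equations}
With $b=0$, equation \eqref{EL} says that
\begin{equation}\label{harm}
\Div(\kappa\nabla\log N)=\Div(\nabla\kappa+\kappa\nabla U)=0
\end{equation}
weakly in $D'$. Hence $U$ is smooth in $D'$, including on the axis. Since $\nu(W)=0$, the formula $\alpha=B[U]+P[\lambda]$ shows that $\alpha$ is smooth in $D'\cap\Pi$ and extends continuously by zero to the axis in $D'$.

We can now compute $\sigma^b=\Delta_2\dot\omega+2\nabla f\cdot\nabla\dot f$, where
$$\dot f=2\re(Yf_\zeta),\qquad\dot\omega=2\re(Y\omega_\zeta)+\re Y_\zeta .$$
By \eqref{omega} we have $\omega_{\zeta\bar\zeta}=-|f_\zeta|^2$. The terms containing $(Y|f_\zeta|^2)_\zeta$ therefore cancel, leaving
$$\sigma^b=4\re\left(b_{\zeta\zeta}+2(b\,\omega_\zeta)_\zeta+2bf_\zeta^2\right).$$
Since $b$ is arbitrary, \eqref{EL} gives
\begin{equation}\label{hopf}
h_{\zeta\zeta}-2\omega_\zeta h_\zeta+2hf_\zeta^2=0 .
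\end{equation}

Equations \eqref{harm} and \eqref{hopf} are invariant under holomorphic changes of coordinate. Locally write $h=\im Z$ with $Z$ holomorphic. Where $Z'\neq0$, use $Z=\hat z+i\hat\rho$ as the coordinate. Then $g$ has the form \eqref{brill} with
$$\hat U=\log N,\qquad\hat\alpha=\alpha+\log(|Z'|/\kappa).$$
Equation \eqref{harm} says that $\hat U$ is harmonic for the flat metric with cylindrical coordinates $(\hat\rho,\hat z,\phi)$, and \eqref{hopf} becomes
\begin{equation}\label{weyl}
\hat\alpha_{\hat\rho}=\hat\rho\left(\hat U_{\hat\rho}^2-\hat U_{\hat z}^2\right),\qquad\hat\alpha_{\hat z}=2\hat\rho\,\hat U_{\hat\rho}\hat U_{\hat z}.
\end{equation}
These are Weyl's form of the static vacuum equations \eqref{static}; see \cite{Weyl,CRS}. The zeros of $Z'$ are isolated, so \eqref{static} holds throughout $D'\cap\Pi$.

On the axis we have $|Z'|=\kappa>0$ and $\hat\alpha=0$. By \eqref{weyl}, $\hat\alpha$ is $\hat\rho^2$ times a smooth axisymmetric function, so $g$ is smooth across the axis. Near infinity, $Z=\zeta+O(1)$, and $\hat U$ is a harmonic function in $L^6$. So $\hat U=-M/r+O(r^{-2})$ for some constant $M$, and $\hat\alpha=O(r^{-2})$. Thus $g$ is asymptotically flat with ADM mass $M$, and $N\to1$.

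We now let $t,t'\downarrow t_0$. The potentials obtained for different choices agree. Indeed, the difference $\tilde N$ of two of them tends to zero and satisfies $|\nabla_g^2\tilde N|\leq Cr^{-3}|\tilde N|$. Integrating twice from infinity gives $\sup_{r\geq R}|\tilde N|\leq CR^{-1}\sup_{r\geq R}|\tilde N|$. So $\tilde N$ vanishes near infinity, and everywhere by unique continuation. This proves (b).

\subsection*{Step 4: the mass}
Let $\chi\in C_c^\infty(\R^3)$. Pairing $\alpha=B[U]+P[\lambda]$ with $\Delta_2(\rho\chi)$ gives
$$\int\chi\,d\lambda=-2\int\nabla\chi\cdot\nabla U\,dx-2\pi\int_\Pi\alpha\,\Delta_2(\rho\chi)\,d\rho\,dz .$$
Both $\kappa$ and $Z'$ are $1+O(r^{-2})$, so $U=-M/r+O(r^{-2})$ and $\alpha=O(r^{-2})$. Take $\chi=\chi_0(r/R)$, where $\chi_0$ is a cutoff equal to $1$ near $0$, and let $R\to\infty$. We get $\lambda(\R^3)=8\pi M$. By \eqref{noloss}, $M=m_B$, which is (c). \qed

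\begin{remark}
We comment on the hypotheses and on what is left open.

Apart from ensuring that admissible extensions exist, inequality \eqref{subcritical} is used only in Proposition \ref{nocollapse}. It plays the role of Aubin's strict inequality in the Yamabe problem. The threshold is the limiting mass of the Mantoulidis--Schoen extensions \cite{MS}, in which the boundary lies at the bottom of a neck.

Axisymmetry enters through \eqref{mu} and \eqref{mass}, which make the mass coercive and the scalar curvature condition convex. We do not know whether non-symmetric extensions of an axisymmetric region can have mass less than $m_B$.

Inside $K$ the outward-minimizing condition obstructs our variations, and we make no claim about an equation there. Where $\partial K$ meets $\Sigma$, Bartnik's boundary conditions hold only in the weak sense that $g$ contains the interior of $\Omega$ and has nonnegative scalar curvature as a measure. Classical regularity there is a free boundary problem, which we have not solved.
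\end{remark}

\section*{Appendix: smoothing Brill metrics}

\begin{proof}[Proof of Lemma \ref{smoothing}]
Write $\alpha=\alpha_0+\beta$, where $(U,\alpha_0)$ is a smooth Brill metric, and let $\mu_0$ be the function \eqref{mu} for the latter. Note that $|\beta|\leq C\rho(1+r)^{-2}$. Let $\eta$ be a smooth nondecreasing function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$, and put
$$\eta_\eps=\eta(\rho/\eps)\left(1-\eta(\eps r)\right).$$
A star will denote mollification in $\Pi$ at a sufficiently small scale, depending on $\eps$. The smooth Brill metric $(U,\alpha_0+(\eta_\eps\beta)^*)$ has curvature function $(\eta_\eps\mu)^*+e_\eps$, where
$$e_\eps=\mu_0-(\eta_\eps\mu_0)^*-\left(2\nabla\eta_\eps\cdot\nabla\beta+\beta\Delta_2\eta_\eps\right)^*.$$
The last term is the sum of one of size $\eps^{-1}(1+r)^{-2}$ supported where $\rho\approx\eps$, and one of size $\eps^3$ supported where $r\approx\eps^{-1}$. Hence $e_\eps\to0$ in $L^p(\R^3)$ for $1<p<2$.

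Let $L=\Delta-\nabla U\cdot\nabla$. Its Green's function is bounded by $C|x-y|^{-1}$. So for small $\eps$, a Neumann series gives a solution of $4Lu=e_\eps u$ with $u\to1$ at infinity. Since $e_\eps=\mu_0$ near infinity, the $k$th derivatives of $u-1$ are $O(r^{-1-k})$. As $\eps\to0$, we have $u-1\to0$ uniformly, in $\dot H^1$, and in $W^{2,p}_{\rm loc}$ for $p<2$.

Replacing $U$ by $U-2\log u$ changes \eqref{mu} by $-4Lu/u$. The resulting metric $g^\eps$ therefore has curvature function $(\eta_\eps\mu)^*\geq0$, and $m(g^\eps)\to m(g)$ by \eqref{mass}. In case (a), $\nabla u\to0$ in $L^2(S)$ by the trace theorem, and the gradients of $(\eta_\eps\beta)^*$ converge boundedly almost everywhere on $S$. So (a) follows from \eqref{area}.

For (b), first create some room. Let $\varphi$ solve $L\varphi=0$ outside $E$, with $\varphi=1$ on $E$ and $\varphi\to0$ at infinity. Choose a thin closed shell around $E$, bounded by level sets of $\varphi$, on which $\nabla\varphi\neq0$. Choose it so that $\beta$ vanishes near the shell and the region it encloses. Let $\Theta$ be a smooth concave function that vanishes near $1$, is affine near $0$, and has $\Theta''(\varphi)<0$ on the shell. Replace $U$ by $U-2\log(1+\delta\Theta(\varphi))$. This leaves $E$ unchanged, keeps $\mu\geq0$, makes $\mu>0$ on the shell, and changes the mass by $O(\delta)$.

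Now repeat the construction with $\chi e_\eps$ in place of $e_\eps$ in the equation for $u$. Here $\chi$ is a cutoff that equals $1$ near the support of $\beta$ and vanishes near the shell and inside it. The resulting curvature function is $\chi(\eta_\eps\mu)^*+(1-\chi)\mu\geq0$. On the shell, $u\to1$ smoothly. So for small $\eps$ we may interpolate across the shell from $u$ to $1$, keeping the scalar curvature positive there. Finally let $\delta\to0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAEH} S. Alexakis, Z. An, A. Ellithy, and L.-H. Huang, \emph{Existence of static vacuum extensions for Bartnik boundary data near Schwarzschild spheres}, arXiv:2411.02802.

\bibitem{AH1} Z. An and L.-H. Huang, \emph{Existence of static vacuum extensions with prescribed Bartnik boundary data}, Camb. J. Math. \textbf{10} (2022); arXiv:2103.15887.

\bibitem{AH2} Z. An and L.-H. Huang, \emph{Strict stability of the ADM mass and static vacuum extensions}, arXiv:2609.28101.

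\bibitem{AJ} M. T. Anderson and J. L. Jauregui, \emph{Embeddings, immersions and the Bartnik quasi-local mass conjectures}, Ann. Henri Poincar\'e \textbf{20} (2019), 1651--1698.

\bibitem{Ba1} R. Bartnik, \emph{New definition of quasilocal mass}, Phys. Rev. Lett. \textbf{62} (1989), 2346--2348.

\bibitem{Ba2} R. Bartnik, \emph{Mass and 3-metrics of non-negative scalar curvature}, Proceedings of the International Congress of Mathematicians (Beijing, 2002), Vol. II, 231--240.

\bibitem{Bray} H. L. Bray, \emph{Proof of the Riemannian Penrose inequality using the positive mass theorem}, J. Differential Geom. \textbf{59} (2001), 177--267.

\bibitem{Brill} D. R. Brill, \emph{On the positive definite mass of the Bondi--Weber--Wheeler time-symmetric gravitational waves}, Ann. Physics \textbf{7} (1959), 466--483.

\bibitem{Bry} E. T. Bryden, \emph{Stability of the positive mass theorem for axisymmetric manifolds}, Pacific J. Math. \textbf{305} (2020), 89--152.

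\bibitem{CRS} C. Cederbaum, O. Rinne, and M. Strehlau, \emph{A flow approach to Bartnik's static metric extension conjecture in axisymmetry}, Pure Appl. Math. Q. \textbf{15} (2019); arXiv:1904.11040.

\bibitem{CY} S. Y. Cheng and S.-T. Yau, \emph{Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. \textbf{28} (1975), 333--354.

\bibitem{Chr} P. T. Chru\'sciel, \emph{Mass and angular-momentum inequalities for axi-symmetric initial data sets. I. Positivity of mass}, Ann. Physics \textbf{323} (2008), 2566--2590.

\bibitem{Cor} J. Corvino, \emph{Scalar curvature deformation and a gluing construction for the Einstein constraint equations}, Comm. Math. Phys. \textbf{214} (2000), 137--189.

\bibitem{Dain} S. Dain, \emph{Proof of the angular momentum-mass inequality for axisymmetric black holes}, J. Differential Geom. \textbf{79} (2008), 33--67.

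\bibitem{DS} C. Dong and A. Song, \emph{Stability of Euclidean 3-space for the positive mass theorem}, Invent. Math. \textbf{239} (2025); arXiv:2302.07414.

\bibitem{HI} G. Huisken and T. Ilmanen, \emph{The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom. \textbf{59} (2001), 353--437.

\bibitem{Jau} J. L. Jauregui, \emph{Smoothing the Bartnik boundary conditions and other results on Bartnik's quasi-local mass}, J. Geom. Phys. \textbf{136} (2019), 228--243.

\bibitem{JL} J. L. Jauregui and D. A. Lee, \emph{Lower semicontinuity of ADM mass under intrinsic flat convergence}, Calc. Var. Partial Differential Equations \textbf{60} (2021); arXiv:1903.00916.

\bibitem{MS} C. Mantoulidis and R. Schoen, \emph{On the Bartnik mass of apparent horizons}, Classical Quantum Gravity \textbf{32} (2015), 205002.

\bibitem{Miao} P. Miao, \emph{On existence of static metric extensions in general relativity}, Comm. Math. Phys. \textbf{241} (2003), 27--46.

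\bibitem{Res} Yu. G. Reshetnyak, \emph{Two-dimensional manifolds of bounded curvature}, Geometry IV, Encyclopaedia Math. Sci. \textbf{70}, Springer, 1993, 3--163.

\bibitem{Weyl} H. Weyl, \emph{Zur Gravitationstheorie}, Ann. Physik \textbf{54} (1917), 117--145.

\end{thebibliography}

\end{document}
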